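\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\mn{\medskip\noindent}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\T{\mathbf{T}}
\def\ep{\epsilon}

\begin{document}

\title{Critical Behavior of the Contact Process\\
at its Second Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a homogeneous tree, the graph that describes the simplest small world
locally, the contact process has a second phase transition at which weak
survival gives way to strong survival. We find the critical behavior there,
for every degree. At the critical value $\lambda_2$ the probability that the
origin is infected at time $t$ is asymptotic to a constant times $t^{-3/2}$.
As $\lambda\uparrow\lambda_2$ the Hausdorff dimension of the limit set has a
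square root singularity. On the finite tree of height $h$, where the extinction
time is known to be linear in $h$ below $\lambda_2$ and doubly exponential above
it, the extinction time at $\lambda_2$ is asymptotic to a constant times $h^3$.
We obtain these results by showing that the infection paths between two distant
space-time points form a thin strand whose height converges to Brownian motion.
\end{abstract}

\section{Introduction}

The small worlds of Watts and Strogatz (1998) combine a lattice with random
long-range connections. Durrett and Jung (2007) studied a version in which the
long-range connections form a random matching. Seen from one individual, this
graph converges to an infinite ``big world," and they proved that when the range
of the lattice connections is large, a discrete time contact process on the big
world has two phase transitions. After the first, the infection can survive.
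Only after the second can it keep returning to the individual who started it.
Fernley (2026) has shown how the second transition affects reinfection times on
random regular graphs. Our goal is to describe what happens at that transition.

For a nearest neighbor ring with a random matching, the big world is the tree of
degree three. We will work on the tree $\T$ in which every vertex has $b+1\ge3$
neighbors, and in continuous time. Infected sites recover at rate 1 and infect
each neighbor at rate $\lambda$. Let $\xi_t$ be the set of infected sites when we
start with only the origin 0 infected, and let
\begin{align*}
\lambda_1&=\inf\{\lambda:\P(\xi_t\ne\emptyset\text{ for all }t)>0\},\\
\lambda_2&=\inf\{\lambda:\P(0\in\xi_t\text{ for arbitrarily large }t)>0\}.
\end{align*}
That $\lambda_1<\lambda_2$ is due to Pemantle (1992), Liggett (1996), and Stacey
(1996). The first transition is known to have mean-field exponents, by work of
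Morrow, Schinazi, and Zhang (1994), Wu (1995), and Schonmann (1998).

To describe what is known about the second, fix a ray $0=e_0,e_1,e_2,\ldots$ and
put
$$
p_t(n)=\P(e_n\in\xi_t),\qquad u(n)=\P(e_n\in\xi_t\text{ for some }t).
$$
By supermultiplicativity the limits
$$
\beta(\lambda)=\lim_{n\to\infty}u(n)^{1/n},\qquad
\eta(\lambda)=-\lim_{t\to\infty}\frac1t\log p_t(0)
$$
exist, and $u(n)\le\beta^n$. Lalley and Sellke (1998) showed that in the weak
survival phase, the set of ends of the tree reached by a surviving infection has
Hausdorff dimension $\log(b\beta)/\log b$ times that of the whole boundary, and
that this fraction is at most $1/2$. Lalley (1999) proved that
\begin{equation}\label{lalley}
\beta(\lambda)<b^{-1/2}\quad\text{for }\lambda<\lambda_2,
\end{equation}
that $\beta(\lambda_2)=b^{-1/2}$, and that $\eta$ is positive below $\lambda_2$
and zero at $\lambda_2$. Section I.4 of Liggett (1999) gives an account of this
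theory.

For branching random walk one can go further by explicit computation. At the
second critical value the mean number of particles at the origin decays like
$t^{-3/2}$, as in the local limit theorem of Sawyer (1978), and the dimension of
the limit set has critical exponent $1/2$, see Hueter and Lalley (2000). It is
natural to conjecture that the contact process does the same; Lalley (2006)
surveys this circle of problems. The difficulty is that at $\lambda_2$ the
process is growing exponentially, and when $b$ is small there is no obvious
sense in which collisions are rare. To our knowledge neither exponent was known
for any $b$.

Our results involve three positive finite constants $a$, $v$, and $\kappa$ that
depend only on $b$. They are identified in Section \ref{backbone}. Let
$$
\Xi(n)=\Bigl(1+\frac{b-1}{b+1}\,n\Bigr)b^{-n/2}.
$$

\begin{theorem}\label{llt}
Let $b\ge2$ and $\lambda=\lambda_2$. For each $n$, as $t\to\infty$,
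$$
p_t(n)\sim\sqrt{\frac2\pi}\,\frac{b(b+1)}{(b-1)^2}\,\frac{a\,\Xi(n)}{(vt)^{3/2}}.
$$
\end{theorem}

\noindent For fixed $t$, the probability that the first infected individual in the
ring with a random matching is infected at time $t$ converges, as the ring grows,
to $p_t(0)$ with $b=2$. So Theorem \ref{llt} describes how the infection leaves
its source when that small world is at its second transition. The next result
concerns the approach to $\lambda_2$.

\begin{theorem}\label{below}
Let $\ep=(\lambda_2-\lambda)/\lambda$. As $\lambda\uparrow\lambda_2$,
$$
\eta(\lambda)\sim\kappa\ep\qquad\text{and}\qquad
1-\sqrt b\,\beta(\lambda)\sim\sqrt{2\kappa\ep/v}.
$$
Hence the dimension of the limit set, as a fraction of the dimension of the
boundary, is $1/2-(1+o(1))\sqrt{2\kappa\ep/v}/\log b$.
\end{theorem}

The value $\lambda_2$ also governs finite trees. Let $\T_h$ be the $b$-ary tree of
height $h$, and let $\tau_h$ be the extinction time on $\T_h$ starting from all
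sites infected. Stacey (2001) and Cranston, Mountford, Mourrat, and Valesin (2014)
showed that $\tau_h$ is of order $h$ when $\lambda<\lambda_2$, while $\log\tau_h$
is of order $b^h$ when $\lambda>\lambda_2$. We can now fill in the remaining case.

\begin{theorem}\label{finite}
If $\lambda=\lambda_2$ then, as $h\to\infty$,
$$
\frac{\tau_h}{h^3}\to\frac{2\log b}{3\pi^2v}\quad\text{in probability.}
$$
\end{theorem}

\noindent The cube has the same origin as the one for critical branching Brownian
motion with absorption, found by Kesten (1978) and sharpened by Berestycki,
Berestycki, and Schweinsberg (2014). Our proof borrows their idea of a moving
barrier.

Seen from a leaf, $\T_h$ converges to the canopy tree, on which the threshold for
survival is the $\lambda_2$ of $\T$; see Mourrat and Valesin (2016). Our last result
says that this transition is of infinite order.

\begin{theorem}\label{canopy}
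There is a $c>0$ so that if $\lambda-\lambda_2$ is positive and small, the contact
process on the canopy tree started from one leaf survives with probability at most
$\exp(-c/\sqrt{\lambda-\lambda_2})$.
\end{theorem}

The proofs begin by showing that at $\lambda_2$ the total time $e_n$ spends infected
has mean of order $b^{-n/2}$ (Section \ref{green}). This is not square summable over
the tree, so the usual triangle diagram is of no help. In Section \ref{upper} we
show that a triangle diagram measured in operator norm is nevertheless finite. An
argument of Aizenman and Newman (1984) then leads to $p_t(0)\le Ct^{-3/2}$. In
Section \ref{backbone} we get exact asymptotics without a lace expansion. The point
is that the probability of a path passing through prescribed space-time points
factors exactly, so that the size of the union of all paths can be studied with two
moments. Section \ref{slab} treats finite trees, and Section \ref{proofs} puts the
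pieces together.

Two related works should be mentioned. Gou\"ezel and Lalley (2013) derived the
exponent $3/2$ for random walks on Fuchsian groups from approximate
multiplicativity of the Green function, which is also our starting point.
Hutchcroft and Pan (2024) studied the analogous transition for percolation on the
product of a tree and $\mathbf Z^d$. Our arguments use the radial symmetry of $\T$,
and do not cover the other big worlds or unequal infection rates. We also do not
prove a lower bound to match Theorem \ref{canopy}.

\section{Kernels and Loops}\label{prelim}

We construct the process from Poisson recovery marks and infection arrows, and write
$(x,s)\to(y,t)$ if there is an infection path between the two points. The
construction is invariant under time reversal. Constants $c$ and $C$ are positive and
may change from line to line, and $\asymp$ means equality up to such constants.

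Let $p_t(x,y)=\P((x,0)\to(y,t))$. This kernel is \emph{radial}: it depends only on the
distance $n$ from $x$ to $y$. For radial kernels we write $f(n)$ or $f(x)=f(0,x)$.
We use $fg$ for the matrix product, $f\cdot g$ for the entrywise product, and $\|f\|$
for the operator norm on $\ell^2$. With $A$ the adjacency matrix, put
$\bar f=(I+A)f(I+A)$. We have $p_{s+t}\le p_sp_t$ and $p_t\le e^{(\lambda A-I)t}$.
Let $\sigma_n$ be the first time $e_n$ is infected. Counting sequences of arrows gives
\begin{equation}\label{speed}
p_t(n)\le\P(\sigma_n\le t)\le b^{-n/2}e^{Ct-n}.
\end{equation}

Hang the tree from one of its ends, and define the height $H$ so that $H(0)=0$ and each
vertex has one neighbor above it and $b$ below. As in Liggett (1996, 1999) we use the
weight $w(x)=b^{H(x)/2}$. On the sphere of radius $n\ge1$ about 0,
\begin{equation}\label{sphere}
\begin{array}{l}
\text{heights $n$ and $-n$ each have total weight $b^{n/2}$, and}\\
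\text{heights $n-2,n-4,\ldots,2-n$ each have total weight $(1-1/b)b^{n/2}$.}
\end{array}
\end{equation}
The transform $\hat f(\theta)=\sum_xf(x)w(x)e^{i\theta H(x)}$ of a radial kernel is
therefore
\begin{equation}\label{transform}
\hat f(\theta)=f(0)+\sum_{n\ge1}b^{n/2}f(n)
\Bigl[2\cos n\theta+\Bigl(1-\frac1b\Bigr)\frac{\sin(n-1)\theta}{\sin\theta}\Bigr].
\end{equation}
Let $\Xi_\theta(n)$ be the average of $we^{i\theta H}$ over the sphere, so that
$|\Xi_\theta|\le\Xi_0=\Xi$. We need the following standard facts, see Fig\`a-Talamanca
and Nebbia (1991). Radial kernels commute and $\widehat{fg}=\hat f\hat g$. If $f\ge0$ is
radial then
\begin{equation}\label{norm}
\|f\|=\sum_xf(x)w(x)=\sum_xf(x)\Xi(x),\qquad f\Xi=\|f\|\,\Xi,
\end{equation}
and when this norm is finite,
\begin{equation}\label{inversion}
f(n)=\int_0^\pi\hat f(\theta)\,\Xi_\theta(n)\,
\frac{2b(b+1)\sin^2\theta}{\pi\bigl((b+1)^2-4b\cos^2\theta\bigr)}\,d\theta.
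\end{equation}
We will write
$$
a_t=\|p_t\|,\qquad G_z=\int_0^\infty e^{-zt}p_t\,dt,\qquad G=G_0,\qquad
q_t=\int_0^tp_sp_{t-s}\,ds.
$$

Two kinds of diagram will be used. Both come from summing over the arrows at which paths
separate or join, and applying the BK inequality: the probability that given connections
occur along disjoint paths is at most the product of their probabilities. See Bezuidenhout
and Grimmett (1991) for continuous time. The bars below account for the step taken along
such an arrow.

\mn\emph{Trees.} Let $L_n$ be the total time $e_n$ is infected. If $k$ points on the time
line of $e_n$ are infected, they are reached by a tree of disjoint paths. For $k=2$ this gives
the tree graph inequality of Aizenman and Newman (1984),
\begin{equation}\label{treegraph}
\E L_n^2\le C\sum_yG(0,y)\,\bar G(y,e_n)^2.
\end{equation}
The case in which one point lies on the path to the other is absorbed in the term $y=e_n$.
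In the same way $\E L_n^k$ is at most $C_k$ times a sum over binary trees with $k$ leaves at
$e_n$, with a factor $\bar G$ for each edge.

\mn\emph{Loops.} Two paths from $(x,0)$ to $(y,t)$ that differ at time $r$ form a \emph{loop
around $r$}: they separate at an arrow before $r$, meet at an arrow after $r$, and are disjoint
in between. Loops that occupy the time interval $[s,s+\ell]$ contribute at most
\begin{equation}\label{loop}
C\,\bigl[p_s\,(\bar f\cdot\bar g)\,p_{t-s-\ell}\bigr](x,y)\,ds\,d\ell,
\end{equation}
where $f$ and $g$ describe the two sides. A side gives $p_\ell$ if we only ask that it exist,
$p_jp_{\ell-j}$ if we count its possible positions at time $s+j$, and $q_\ell$ if we also
integrate over $j$.

\section{The Green Function}\label{green}

Let $\lambda_*=\sup\{\lambda:a_t<1\text{ for some }t\}$, which is positive. Since $a_t$ is
submultiplicative, $\|G\|<\infty$ for $\lambda<\lambda_*$. It follows that
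$\lambda_*\le\lambda_2$, and that $u(n)\le G(n)\le\|G\|b^{-n/2}$ below $\lambda_*$. Thus
$u(n)\le\beta^n\le b^{-n/2}$ there, and by left continuity of $u(n)$ we have
$\beta(\lambda_*)\le b^{-1/2}$. Since $a_t$ is continuous in $\lambda$,
\begin{equation}\label{age1}
a_t\ge1\quad\text{for all $t$ when }\lambda=\lambda_*.
\end{equation}

\begin{lemma}\label{crude}
If $\lambda\le\lambda_*$ then $G(n)\le Cb^{-5n/11}$.
\end{lemma}

\begin{proof}
The idea is that a site which is infected for a long time gets many chances to infect a distant
one. Take $\lambda=\lambda_*$, and choose $m\ge1$ and $S$ with $\P(\sigma_m\le S)\ge\beta^{1.05m}$.
Fix $i\ge1$. From any stopping time at which $e_n$ is infected, the infection reaches $e_{n+mi}$
within time $iS$ with probability at least $s=\beta^{1.05mi}$. Start such a trial at $\sigma_n$,
and start each new trial at the first time $e_n$ is infected after the previous one has ended.

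Let $J=\lceil1/s\rceil$. If $L_n>JiS$ there are more than $J$ trials. Decomposing according to
the first success,
$$
u(n+mi)\ge\P(\text{some trial succeeds})\ge Js\,\P(\text{$J$ trials occur and fail}).
$$
Hence $\P(L_n>JiS)\le2\beta^{n+mi}$. Since $JiS\le C\beta^{-1.1mi}$, we get
$$
\P(L_n>k)\le Cb^{-n/2}k^{-9/10}\quad\text{for }k\ge1,
$$
and by monotonicity this holds for all $\lambda\le\lambda_*$.

Now let $\lambda<\lambda_*$, so that $D=\sum_yG(y)^3$ is finite. By (\ref{treegraph}) and
H\"older's inequality, $\E L_n^2\le CD$. For $K\ge1$ we therefore have
$$
G(n)=\E L_n\le Cb^{-n/2}K^{1/10}+CD/K.
$$
Taking $K=(b^{n/2}D)^{10/11}$ gives $G(n)\le Cb^{-5n/11}D^{1/11}$. Cubing and summing over the
tree gives $D\le CD^{3/11}$. So $D$ is bounded uniformly in $\lambda<\lambda_*$, and monotone
convergence completes the proof.
\end{proof}

Let $u_z(n)=\E(e^{-z\sigma_n};\sigma_n<\infty)$.

\begin{prop}\label{gf}
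We have $\lambda_*=\lambda_2$. For $\lambda_2/2\le\lambda\le\lambda_2$ and $0\le z\le1$ there is
a $\mu=\mu(\lambda,z)\in[0,C]$ so that, uniformly in $\lambda$, $z$, and $n$,
$$
u_z(n)\asymp G_z(n)\asymp b^{-n/2}e^{-\mu n},\qquad\|G_z\|\asymp\mu^{-2}.
$$
Moreover $\mu(\lambda_2,z)\le C\sqrt z$.
\end{prop}

\begin{proof}
Let $\lambda_*/2\le\lambda\le\lambda_*$. A path to $e_{n+m+1}$ must use an arrow from $e_n$ to
$e_{n+1}$. This and the strong Markov property give
\begin{equation}\label{subsuper}
G_z(n+m+1)\le\lambda G_z(n)G_z(m),\qquad G_z(n+m)\ge u_z(n)G_z(m).
\end{equation}
As $u_z(1)\ge c$ and $1/2\le G_z(0)\le C$, it follows that $G_z(n+1)\asymp G_z(n)$, that
$G_z(n+m)\le CG_z(n)G_z(m)$, and that $u_z(n)\le2G_z(n)$.

We claim that $r(n)=G_z(n)/u_z(n)$ is bounded. Kill the whole process at an independent
exponential time of rate $z$, and let $L$ be the time $e_n$ is infected before the killing. Then
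$\E L=G_z(n)$ and $\P(L>0)=u_z(n)$, so $r(n)\le\E L^2/G_z(n)$ by Cauchy--Schwarz. As in
(\ref{treegraph}),
$$
\E L^2\le C\sum_yG_z(0,y)\,\bar G_z(y,e_n)\,\bar G(y,e_n).
$$
There are at most $Cb^i$ vertices $y$ whose nearest point in $\{e_0,\ldots,e_n\}$ is $e_{n-j}$ and
is at distance $i$. By (\ref{subsuper}) each contributes at most
$$
CG_z(n-j)G_z(j)G(j)G(i)^3\le CG_z(n)\,r(j)\,G(j)\,G(i)^3.
$$
Lemma \ref{crude} now gives $r(n)\le C\sum_{j\le n}r(j)b^{-5j/11}$. Since $r(j)\le C^{j+1}$, we can
separate off a fixed number of terms to get $r(n)\le C+\frac12\max_{j\le n}r(j)$, which proves the
claim.

We now have $G_z(n+m)\asymp G_z(n)G_z(m)$, so $G_z(n)\asymp b^{-n/2}e^{-\mu n}$ for some $\mu$, and
$0\le\mu\le C$ because $c^n\le u_z(n)\le b^{-n/2}$. By (\ref{norm}),
$\|G_z\|\asymp\sum_n(1+n)e^{-\mu n}\asymp\mu^{-2}$. At $\lambda_*$, (\ref{age1}) gives
$\|G_z\|\ge1/z$, so $\mu\le C\sqrt z$, including at $z=0$. Thus $\beta(\lambda_*)=b^{-1/2}$, and
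(\ref{lalley}) implies $\lambda_*=\lambda_2$.
\end{proof}

From now on $\lambda=\lambda_2$ unless we say otherwise, so $u(n)\asymp G(n)\asymp b^{-n/2}$.
If $x_1,x_2,x_3$ span a subtree with $\ell$ edges then
\begin{equation}\label{three}
\sum_y\bar G(x_1,y)\,\bar G(x_2,y)\,\bar G(x_3,y)\le Cb^{-\ell/2}.
\end{equation}
Indeed, if $y$ is at distance $i$ from the subtree, and its nearest point there is at distance $j$
from the median of $x_1,x_2,x_3$, then the three distances add up to $\ell+j+3i$. Using
(\ref{three}) to remove the leaves of a binary tree one at a time, we find
\begin{equation}\label{moments}
\E L_n^k\le C_kb^{-n/2}\quad\text{for all }k\ge1.
\end{equation}

\section{An Upper Bound on the Infection Probability}\label{upper}

Put $F_t=\sum_nb^{n/2}p_t(n)$. The first step is to turn what we know about space into information
about time.

\begin{lemma}\label{time}
For all $t$ and $n$,
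$$
F_t\le C\log(2+t),\qquad\int_t^\infty p_s(n)\,ds\le Cb^{-n/4}(1+t)^{-1/9}.
$$
\end{lemma}

\begin{proof}
Let $S_k$ be the event that $e_k$ is infected at some time $\le t$ and at some time $\ge t$. We first
show that
\begin{equation}\label{straddle}
\sum_kb^{k/2}\,\P(S_k)\le C\log(2+t).
\end{equation}
By (\ref{speed}) we need only consider $k\le n$, where $n=\lceil C(2+t)\rceil$. Let $E_k$ be the event
that $S_k$ occurs and that, from the first time $\ge t$ at which $e_k$ is infected, there is a path from
$e_k$ to $e_n$. Then $\P(E_k)=\P(S_k)u(n-k)\ge cb^{-n/2}b^{k/2}\P(S_k)$. On $E_l$ the site $e_l$ is
infected by time $t$, so for $k<l$,
$$
\P(E_k\cap E_l)\le u(l)\,u(n-k)\le b^{-n/2}b^{-(l-k)/2}.
$$
Each $E_k$ implies that $e_n$ is infected. If $k$ runs over one residue class modulo
$\lceil4\log_bn\rceil$, Bonferroni's inequality gives $\sum_k\P(E_k)\le u(n)+b^{-n/2}\le2b^{-n/2}$.
Adding up the classes proves (\ref{straddle}), and with it the bound on $F_t$.

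Let $R(t)$ be the probability that 0 is infected at some time $\ge t$. Then
$\P(S_k)\ge\P(\sigma_k\le t)R(t)$. Take $z=C_1/t$, with $t\ge C_1$, and $k\le z^{-1/2}$. By
Proposition \ref{gf},
$$
\P(\sigma_k\le t)\ge u_z(k)-e^{-zt}u(k)\ge(c-e^{-C_1})b^{-k/2}.
$$
Fixing $C_1$ large and using (\ref{straddle}), we get $R(t)\le Ct^{-1/2}\log(2+t)$. The probability
that $e_n$ is infected after time $t$ is at most $R(t)/u(n)$. By Cauchy--Schwarz and (\ref{moments}),
$\int_t^\infty p_s(n)\,ds\le CR(t)^{1/2}$. The integral is also at most $Cb^{-n/2}$, and the geometric
mean of the two bounds gives the result.
\end{proof}

\begin{lemma}\label{triangle}
$\int_0^\infty\|\bar p_t\cdot\bar q_t\|\,dt<\infty$.
\end{lemma}

\begin{proof}
The integral $\int_0^tp_s(j)p_{t-s}(k)\,ds$ is the expected measure of the set of $s$ with
$(0,0)\to(e_j,s)\to(e_{j+k},t)$. Split this set according to whether $e_j$ has been infected for more than
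$K$ units of time before $s$. With $K=(1+t)^{1/30}$, (\ref{moments}) gives
\begin{align*}
\int_0^tp_s(j)p_{t-s}(k)\,ds&\le Kp_t(j+k)+u(k)\,\E(L_j;L_j>K)\\
&\le Kp_t(j+k)+Cb^{-(j+k)/2}/(1+t).
\end{align*}
To compute $q_t(n)$ we sum this over $j=m+i$ and $k=n-m+i$, where $0\le m\le n$ and $i\ge0$, with
multiplicity at most $Cb^i$. For $i>C(1+t)$ we use (\ref{speed}) instead. The result is
$$
q_t(n)\le C(n+1)b^{-n/2}(KF_t+1)\le C\,\Xi(n)(1+t)^{1/20}.
$$
By (\ref{norm}), $\|\bar p_t\cdot\bar q_t\|\le C(1+t)^{1/20}\sum_n(1+n)^2p_t(n)$. This is integrable by
Lemma \ref{time}.
\end{proof}

Suppose $(x,0)\to(y,t)$. We call the union of all paths between the two points the \emph{backbone}, and let
$W_r\ge1$ be the number of its sites at time $r$. Define the finite measure
$$
Q_t(\,\cdot\,)=\sum_xw(x)\,\P\bigl(\,\cdot\,;(0,0)\to(x,t)\bigr)
$$
on pairs consisting of an endpoint and a configuration. We also write $Q_t[\,\cdot\,]$ for integrals. Since
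disjoint time intervals are independent,
\begin{equation}\label{first}
Q_t[1]=a_t,\qquad Q_t[W_r]=a_ra_{t-r}.
\end{equation}
The next lemma is a version of the differential inequality of Aizenman and Newman (1984). We will need it
again for finite trees.

\begin{lemma}\label{AN}
Consider the process on $\T$ or on $\T_h$, with infection rate $\lambda_2$ and recovery rate at least 1.
Define $p$, $q$, and $G_z$ for this process, and let $\chi(z)=\|G_z\|$. Suppose that $z\ge-1$, that $\chi$ is
finite near $z$, and that $e^{-z\ell}\|\bar p_\ell\cdot\bar q_\ell\|\le\Delta(\ell)$ with $\Delta$ integrable.
Then $(1/\chi)'(z)\ge c$, where $c>0$ depends only on $b$ and $\Delta$.
\end{lemma}

\begin{proof}
On $\T_h$, let $\phi$ be the positive unit eigenvector of $G_z$, and replace $Q_t$ by
$\sum_{x,y}\phi(x)\phi(y)\P(\,\cdot\,;(x,0)\to(y,t))$. In either case, start from $e^{-zt}Q_t\,dt$ and mark a
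point of the backbone according to Lebesgue measure, calling its time $r$. The resulting measure has mass
$\chi^2$, and the integral of $1/W_r$ with respect to it is $\int te^{-zt}Q_t[1]\,dt=-\chi'$.

By (\ref{loop}), the event that the marked point lies on a loop of duration more than $S$ has mass at most
$C\chi^2\int_S^\infty\Delta$. Fix $S$ so that this is at most $\chi^2/4$. Off this event, each other backbone
site at time $r$ lies opposite the marked point on a loop of duration at most $S$. By (\ref{loop}) and
$p_t\le e^{\lambda At}$, the number of sites with this property has integral at most $C_S\chi^2$. So
$W_r\le1+4C_S$ on a set of mass at least $\chi^2/2$, and $-\chi'\ge c\chi^2$.
\end{proof}

\begin{prop}\label{ub}
For $t\ge1$,
\begin{gather}
\sum_xp_t(x)w(x)e^{c|H(x)|/\sqrt t}\le C,\label{expmom}\\
p_t\le Ct^{-3/2}\,\Xi,\qquad
|\hat p_t(\theta)|\le C\min\bigl\{1,1/(\sqrt t\sin\theta)\bigr\}\quad\text{for }0<\theta<\pi.\label{point}
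\end{gather}
In particular $1\le a_t\le C$ for all $t$.
\end{prop}

\begin{proof}
By Lemma \ref{time} and (\ref{speed}), $a_t$ grows at most polynomially, so $\|G_z\|<\infty$ for $z>0$. Lemmas
\ref{triangle} and \ref{AN} give $\|G_z\|\le C/z$. Hence $\mu=\mu(\lambda_2,1/t)\asymp t^{-1/2}$.

The function $m_s=\sum_xp_s(x)w(x)e^{\mu|H(x)|/2}$ is submultiplicative, and by Proposition \ref{gf},
$\int_0^tm_s\,ds\le C\sum_n(1+n)e^{-\mu n/2}\le Ct$. So there is an $s\le t$ with $m_s+m_{t-s}\le C$, and
(\ref{expmom}) follows.

In the same way $\int_0^tF_s\,ds\le C/\mu$, so $F_s\le C/\sqrt t$ for some $s\le t/4$. By (\ref{transform}),
$|\hat p_s(\theta)|\le\min\{a_s,3F_s/\sin\theta\}$. Applying (\ref{inversion}) to the right side of
$p_t\le(p_s)^4p_{t-4s}$ gives
$$
p_t\le C\,\Xi\int_0^\pi\min\bigl\{1,(\sqrt t\sin\theta)^{-4}\bigr\}\sin^2\theta\,d\theta\le Ct^{-3/2}\,\Xi.
$$
Use this for $n\le\sqrt t$, and the bound $\sum_nnb^{n/2}p_t(n)\le Ca_t$ for larger $n$, to see that
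$F_t\le C/\sqrt t$ for every $t\ge1$. This gives the bound on $\hat p_t$.
\end{proof}

\section{Limit Theorems for the Backbone}\label{backbone}

For $r\le s$, let $Z_{r,s}$ be the number of pairs of backbone points $(y,r)$, $(y',s)$ for which there is no
path from the first to the second.

\begin{lemma}\label{pairs}
For $0\le r\le s\le t$,
\begin{equation}\label{second}
Q_t[W_rW_s]=a_ra_{s-r}a_{t-s}+Q_t[Z_{r,s}],\qquad Q_t[Z_{r,s}]\le\frac C{1+s-r}.
\end{equation}
If $t\ge1$ then $\E(Z_{r,s};(0,0)\to(x,t))\le Ct^{-3/2}(1+s-r)^{-1/2}\,\Xi(x)$.
\end{lemma}

\begin{proof}
The pairs that are joined by a path contribute exactly $a_ra_{s-r}a_{t-s}$. For any other pair, paths through the
two points cannot meet during $[r,s]$, so the points lie on opposite sides of a loop of duration $\ell\ge s-r$.
Given $\ell$, the starting time of the loop ranges over an interval of length at most $\ell$.

Applying (\ref{point}) to the longer factor and (\ref{norm}) to the other, we have
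$p_jp_{\ell-j}\le C(1+\ell)^{-3/2}\Xi$. Also $\|\Xi\cdot\Xi\|=\sum_x\Xi(x)^3<\infty$. So (\ref{loop}) gives
$Q_t[Z_{r,s}]\le C\int_{s-r}^\infty(1+\ell)^{-2}d\ell$. If instead we bound the two outer factors in (\ref{loop})
pointwise, we get
$$
C\,\Xi(x)\int_{s-r}^t(1+\ell)^{-2}(1+t-\ell)^{-3/2}\,d\ell,
$$
which gives the last statement.
\end{proof}

Equation (\ref{second}) says that $a_t$ is nearly a positive definite function. This forces its averages to
converge.

\begin{lemma}\label{cesaro}
Let $c\le m_t\le C$. Suppose that for each $t$ there are a measure $Q_t$ and variables $W_r\ge0$, $0\le r\le t$,
with $Q_t[W_rW_s]=m_rm_{s-r}m_{t-s}+O(1/(1+s-r))$ for $r\le s$. Then $t^{-1}\int_0^tm_s\,ds$ converges. The same
holds in discrete time.
\end{lemma}

\begin{proof}
Put $W_r=0$ outside $[0,t]$, and let $W^\ell_r$ be the average of $W$ over $[r,r+\ell]$, where $\ell\ge2$. With
$\tilde m$ the Laplace transform of $m$,
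\begin{multline*}
z^2\int_0^\infty e^{-zt}\,Q_t\Bigl[\int_{-\infty}^\infty(W^\ell_r)^2dr\Bigr]dt\\
=(z\tilde m(z))^2\,\frac2{\ell^2}\int_0^\ell(\ell-j)e^{-zj}m_j\,dj+O\Bigl(\frac{\log\ell}\ell\Bigr).
\end{multline*}
By Jensen's inequality, the left side does not increase when $\ell$ is replaced by an integer multiple $k\ell$.
Divide by $(z\tilde m(z))^2\ge c^2$ and let $z\to0$. For $M(\ell)=2\ell^{-2}\int_0^\ell(\ell-j)m_j\,dj$ we obtain
$M(k\ell)\le M(\ell)+C(\log\ell)/\ell$. Since $|M'(\ell)|\le C/\ell$, it follows that $\limsup M\le\liminf M$, so $M$
converges. The derivative of $\ell^2M(\ell)/2$ is the increasing function $\int_0^\ell m_j\,dj$, and the monotone
density theorem finishes the proof. In discrete time, replace the integrals by sums.
\end{proof}

Let $N=\int_0^tW_r\,dr$ be the total length of the backbone. For an interval $I\subset[0,t]$, let $W_I$ be the
average of $W_r$ over $I$.

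\begin{prop}\label{lln}
The limit $a=\lim_{t\to\infty}a_t$ exists. Furthermore:

$(a)$ $Q_t[(W_I-a)^2]\to0$ as $|I|\to\infty$, uniformly in $t$ and $I\subset[0,t]$.

$(b)$ If $I=[t/3,2t/3]$ then $\E(|W_I-a|;(0,0)\to(x,t))\le o(t^{-3/2})\,\Xi(x)$, uniformly in $x$.
\end{prop}

\begin{proof}
Let $a\ge1$ be the limit of the averages of $a_t$, given by Lemma \ref{cesaro}. As $z\to0$, the Laplace transform
satisfies $\tilde a\sim a/z$, $\tilde a'\sim-a/z^2$, and $\tilde a''\sim2a/z^3$. By (\ref{first}) and
(\ref{second}),
$$
\int_0^\infty e^{-zt}Q_t[(N-at)^2]\,dt=2\tilde a^3+4a\tilde a\tilde a'+a^2\tilde a''+o(z^{-3})=o(z^{-3}).
$$
Fix $\delta>0$ and let $B_t=Q_t(N<(a-\delta)t)$. By Chebyshev's inequality, $t^{-1}\int_0^tB_s\,ds\to0$. If we cut a
path at time $r$, the backbones of the two pieces are contained in the whole backbone. Hence
$B_t\le B_ra_{t-r}+a_rB_{t-r}$, and averaging over $r$ shows that $B_t\to0$.

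Let $a^*=\limsup a_t$. We have
$$
(a-\delta)(a_t-B_t)\le Q_t[N/t]=\frac1t\int_0^ta_{t-r}\,dr+\frac1t\int_0^t(a_r-1)a_{t-r}\,dr.
$$
Since $a_r\ge1$, letting $t\to\infty$ and then $\delta\to0$ gives $aa^*\le a+(a-1)a^*$, that is, $a^*\le a$. It follows
that $t^{-1}\int_0^t|a_r-a|\,dr\to0$. Now (\ref{first}) and (\ref{second}) give
$$
0\le Q_t[(N/t-a)^2]=a^2(a_t-a)+o(1),
$$
so $a_t\to a$. Part $(a)$ follows by expanding the square and using (\ref{first}) and (\ref{second}) once more.

For $(b)$, write $I=[r_0,r_1]$, choose a path, and consider the backbone between its points at times $r_0$ and $r_1$. At
time $r\in I$ this omits at most $Z_{r_0,r}+Z_{r,r_1}$ sites of the whole backbone. By Lemma \ref{pairs}, the omitted sites
contribute $O(t^{-2})\Xi(x)$. What remains is at most $(p_{t/3}\,f\,p_{t/3})(x)$, where
$$
f(y)=\E\bigl(|3N/t-a|;(0,0)\to(y,t/3)\bigr).
$$
This is at most $Ct^{-3/2}\|f\|\,\Xi(x)$, and $\|f\|\to0$ by $(a)$.
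\end{proof}

Part $(a)$ lets us replace $Q_t$, with a small error in total variation, by $W_IQ_t/a$. The latter is $1/a$ times the
average over $r\in I$ of the measure obtained by putting independent samples from $Q_r$ and $Q_{t-r}$ end to end. We will
call this \emph{cutting in $I$}. For example, as $|I|\to\infty$, uniformly in $t$ and $\theta$,
\begin{equation}\label{cut}
\hat p_t(\theta)=\frac1{a|I|}\int_I\hat p_r(\theta)\,\hat p_{t-r}(\theta)\,dr+o(1).
\end{equation}
To identify the diffusion constant, we apply Lemma \ref{cesaro} again, with distance in the role of time.

\begin{lemma}\label{space}
The Ces\`aro means of $g(n)=b^{n/2}G(n)$ converge to a limit $g\in(0,\infty)$.
\end{lemma}

\begin{proof}
Use the measure $b^{n/2}\int_0^\infty\P(\,\cdot\,;(0,0)\to(e_n,t))\,dt$, and let $V_k$ be the time the backbone spends at
$e_k$. For $k\le l\le n$, the product $V_kV_l$ measures pairs of backbone points. Pairs joined by a path from $e_k$ to $e_l$
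contribute exactly $g(k)g(l-k)g(n-l)$. Pairs joined in the other order contribute
$b^{n/2}G(l)G(l-k)G(n-k)\le Cb^{-(l-k)}$.

The remaining pairs lie on opposite sides of a loop, say from $y$ to $y'$. Bound the connection from $e_l$ to $y'$ using
$p_s\le u\le G$, and integrate freely over the other five durations. By (\ref{three}), the contribution is at most
\begin{multline*}
Cb^{n/2}\sum_yG(0,y)G(y,e_k)G(y,e_l)\sum_{y'}G(e_k,y')G(e_l,y')G(y',e_n)\\
\le Cb^{n/2}b^{-l/2}b^{-(n-k)/2}=Cb^{-(l-k)/2}.
\end{multline*}
So Lemma \ref{cesaro} applies.
\end{proof}

Define
$$
v=\frac{2ab}{(b-1)g}.
$$

\begin{prop}\label{bm}
Select a path $\gamma$ in the backbone by any measurable rule, which may use extra randomness. Under $Q_t/a_t$, the
process $H(\gamma_{st})/\sqrt t$, $0\le s\le1$, converges weakly to Brownian motion with variance $v$ per unit time. For
fixed $s$, the values given by two rules differ by an amount that tends to 0 in probability.
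\end{prop}

\begin{proof}
We begin with the endpoint. Let $\varphi_t(s,\theta)=\hat p_{st}(\theta/\sqrt t)/a$, which is real. By (\ref{expmom}) it is
Lipschitz in $\theta$, and $|\varphi_t(s,\theta)-1|\le C|\theta|\sqrt s+o(1)$ for $s>0$. Taking $I=[0,\delta t]$ in
(\ref{cut}), we see that $\varphi_t(s,\theta)$ is within $C|\theta|\sqrt\delta+o(1)$ of its average over $[s-\delta,s]$. So
every sequence $t\to\infty$ has a subsequence along which $\varphi_t$ converges, locally uniformly in $s>0$ and $\theta$, to a
continuous function $\varphi$. Shrinking $I/t$ to a point in (\ref{cut}) gives
$\varphi(s+s',\theta)=\varphi(s,\theta)\varphi(s',\theta)$. Thus $\varphi=e^{-s\psi(\theta)}$ with $\psi\ge0$ continuous.

Let $g_z(n)=b^{n/2}G_z(n)$ and fix $\zeta>0$. Then $t^{-1}\hat G_{\zeta/t}(\theta/\sqrt t)\to a/(\zeta+\psi(\theta))$ along the
subsequence. Since $\sum_ng_{\zeta/t}(n)=O(\sqrt t)$, formula (\ref{transform}) turns this into
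\begin{equation}\label{sine}
\Bigl(1-\frac1b\Bigr)\frac1{\sqrt t}\sum_ng_{\zeta/t}(n)\sin\frac{n\theta}{\sqrt t}\to\frac{a\theta}{\zeta+\psi(\theta)},
\end{equation}
and the left side is bounded. By (\ref{point}), $0\le g(n)-g_z(n)\le C(1+n)\sqrt z$. Integrate (\ref{sine}) against a smooth
$f\ge0$ with compact support in $(0,\infty)$. The sine transform of $f$ is smooth and rapidly decreasing, and its integral over
$(0,\infty)$ is $\int f(\theta)\,d\theta/\theta$. By Lemma \ref{space},
$$
\Bigl(1-\frac1b\Bigr)g\int\frac{f(\theta)}\theta\,d\theta+O(\sqrt\zeta)
=\int\frac{a\theta f(\theta)}{\zeta+\psi(\theta)}\,d\theta.
$$
Letting $\zeta\downarrow0$ gives $\psi(\theta)=v\theta^2/2$, whatever the subsequence. Hence
\begin{equation}\label{clt}
\hat p_t(\theta/\sqrt t)\to ae^{-v\theta^2/2}\quad\text{locally uniformly in }\theta.
\end{equation}

Next we check tightness. For $s-r\ge1$, summing over the positions at times $r$ and $s$ and using (\ref{expmom}) gives
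$Q_t[|H(\gamma_s)-H(\gamma_r)|^4]\le C(s-r)^2$. The event that $\gamma$ makes at least $k\ge1$ jumps in a given unit interval has
mass at most $C^k/k!$. So Kolmogorov's criterion applies.

The bound on $Q_t[Z_{r,r}]$ in Lemma \ref{pairs} is a convergent sum over marked loops, which does not depend on $r$ or $t$.
Therefore the event that the backbone has two sites more than distance $R$ apart at time $r$ has mass tending to 0 as
$R\to\infty$, uniformly in $r$ and $t$. This proves the statement about two rules.

Finally, given $0<s_1<\dots<s_k<1$, cut in $[s_kt,s_kt+\sqrt t]$. Since the rule does not matter, we may select a path in each
piece separately. By tightness, moving $s_kt$ to the cutting time has no effect in the limit. The last increment is then
independent of the others, and it is asymptotically normal by (\ref{clt}). Induction on $k$ gives the finite dimensional
distributions.
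\end{proof}

To move below $\lambda_2$ we will add extra recovery marks. These matter when they fall where the backbone has width one.

\begin{prop}\label{kill}
There is a $\kappa>0$ with the following property. Add recovery marks at rate $\ep$, and let $t\to\infty$ with
$\ep t\to s\in[0,\infty)$. Given the original configuration, the probability that some path in the backbone avoids the new marks
converges in $Q_t$-measure to $e^{-\kappa s}$.
\end{prop}

\begin{proof}
Let $\Pi(r,r')=Q_{r+r'}(W_r=1)$. Cut in $[r+\ell,r+2\ell]$. If the cut is at time $j$, the first piece has the same sites at time
$r$ as the whole backbone, except on a set of mass at most $Q_{r+r'}[Z_{r,j}]\le C/\ell$. Hence
$$
\lim_{\ell\to\infty}\,\limsup_{r'\to\infty}\,\sup_r\Bigl|\Pi(r,r')-\frac1\ell\int_\ell^{2\ell}\Pi(r,j)\,dj\Bigr|=0.
$$
The same holds with the variables exchanged. So $\Pi(r,r')$ has a limit as $r,r'\to\infty$, which we call $a\kappa$. Cutting in
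the middle third of $[r,r']$ shows in the same way that $Q_t(W_r=W_{r'}=1)\to a\kappa^2$ when $r$, $r'-r$, and $t-r'$ tend to
infinity. Thus $M=\int_0^t1_{\{W_r=1\}}dr$ satisfies $Q_t[(M/t-\kappa)^2]\to0$.

To see that $\kappa>0$, let $t=r+\delta+r'$, and let $B$ be the set of $y$ with $(y,r+\delta)\to(x,t)$. Work under
$\sum_xw(x)\P$. The event $\xi_r\cap B\ne\emptyset$ has mass $a_{r+r'}\ge1$, and $|\xi_r\cap B|$ has integral $a_ra_{r'}\le C$. So for
a constant $K$, the event $1\le|\xi_r\cap B|\le K$ has mass at least $1/2$. The event that a nonempty sequence of arrows in
$[r,r+\delta]$ leads from $\xi_r$ to $B$ has mass at most $C\delta\le1/4$, if $\delta$ is small. Neither event depends on the recovery
marks in $[r,r+\delta]$. With probability at least $e^{-\delta}(1-e^{-\delta})^K$ these marks miss exactly one site of $\xi_r\cap B$. If
this and the first event occur and the second does not, then $W=1$ throughout the interval. Hence $\kappa>0$.

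The new marks avoid the part of the backbone that has width one with probability $e^{-\ep M}$, and otherwise they block every path.
Suppose they avoid it. Let $r_1<r_2<\cdots$ be the times of the new marks on the backbone, and choose an unmarked backbone site at each
$r_i$. If $Z_{r_i,r_{i+1}}=0$ for all $i$, these sites can be joined to form a path that avoids all the marks. The event that some
$W_{r_i}$ exceeds $K'$ has mass at most $\ep\int_0^tQ_t[W_r^2]\,dr/K'\le C\ep t/K'$. Outside it, the event that some $Z_{r_i,r_{i+1}}$ is
positive has mass at most
$$
(\ep K')^2\iint_{r<r'}Q_t[Z_{r,r'}]\,dr\,dr'\le C(\ep K')^2\,t\log t\to0.
$$
Since $K'$ is arbitrary, the proof is complete.
\end{proof}

\section{Exponential Decay on Finite Trees}\label{slab}

The set $\{x:0\le H(x)\le K\}$ is a disjoint union of copies of $\T_K$. Let $p^K_t(x,y)$ be the probability of a path inside $\T_K$ when
the recovery rate is $1+\ep$. By submultiplicativity, $\eta_K=-\lim_{t\to\infty}t^{-1}\log\|p^K_t\|$ exists and
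$\|p_t^K\|\ge e^{-\eta_Kt}$. Put
$$
\rho=\pi^2v/2.
$$

\begin{prop}\label{rate}
Let $K\to\infty$ with $\ep K^2\to\omega\in[0,\infty)$, and put $\nu=\rho+\kappa\omega$. Then $K^2\eta_K\to\nu$. For each $\delta>0$ and
large $K$,
\begin{equation}\label{slabub}
\|p_t^K\|\le C_\delta\,e^{-(1-\delta)\nu t/K^2}\quad\text{for all }t.
\end{equation}
\end{prop}

\begin{proof}
Let $P(y,s)$ be the probability that the Brownian motion of Proposition \ref{bm}, started at $y$, stays in $[0,1]$ until time $s$. Both
$\sup_yP(y,s)$ and $\int_0^1P(y,s)\,dy$ are of order $e^{-\rho s}$. Select a path that stays in $\T_K$ and avoids the extra marks whenever there
is one, and failing that, a path that avoids the extra marks if possible. The scaling limit does not depend on the selection, so by Proposition
\ref{kill} it is independent of whether the extra marks can be avoided. Thus if $H(x)/K\to y$,
\begin{equation}\label{stay}
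\sum_{x'}p^K_{sK^2}(x,x')\,\frac{w(x')}{w(x)}\to ae^{-\kappa\omega s}P(y,s).
\end{equation}
The Schur test gives $\limsup_K\|p^K_{sK^2}\|\le Ce^{-\nu s}$. Fixing $s$ large, and using submultiplicativity and $\|p^K_t\|\le C$, we obtain
(\ref{slabub}).

For the other direction we use Lemma \ref{AN}. By (\ref{point}), the rows of $p_t$ have $\ell^2$ norm at most $C(1+t)^{-3/4}$. Splitting off time
$\delta\ell$ at each end and using (\ref{slabub}) in the middle shows that the entries of $p^K_\ell$ are at most
$C(1+\ell)^{-3/2}e^{-(1-3\delta)\nu\ell/K^2}$. Multiplying by the bound on $\|q^K_\ell\|$ that comes from (\ref{slabub}), with $\delta$ small,
$$
\|\bar p^K_\ell\cdot\bar q^K_\ell\|\le C(1+\ell)^{-1/2}e^{-1.9\nu\ell/K^2}.
$$
By (\ref{point}) this norm is also at most $C(1+\ell)^{-2}$. The geometric mean of the two bounds, with weights $3/5$ and $2/5$, is at most
$C(1+\ell)^{-1.1}e^{-1.1\nu\ell/K^2}$. So $(1/\chi)'(z)\ge c$ for $z>\max\{-\eta_K,-1.1\nu/K^2\}$, with $c$ independent of $K$.

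Suppose that $K^2\eta_K\ge(1+\delta)\nu$ along a subsequence, where $0<\delta<0.1$. Integrating, we get $\chi(-\nu/K^2)\le CK^2/\delta$. On the other
hand, each level of $\T_K$ contributes the same amount to $\sum_xw(x)^2$. Using $w$ as a test vector, (\ref{stay}) and Fatou's lemma give
$$
\liminf_K K^{-2}\chi(-\nu/K^2)\ge a\int_0^\infty e^{\rho s}\int_0^1P(y,s)\,dy\,ds=\infty,
$$
a contradiction.
\end{proof}

In the next two lemmas $\ep=0$.

\begin{lemma}\label{root}
Fix $y>0$. Starting from the root of $\T_K$, the probability that the root is infected at some time $\ge yK^3$ is at least $e^{-\rho yK-o(K)}$.
\end{lemma}

\begin{proof}
Fix a small $\alpha>0$, let $s=(y+2\alpha)K^3$, and let $U$ be the set of vertices of height more than $(1-\alpha)K$. By Proposition \ref{rate},
$\|p_s^K\|\ge e^{-\rho(y+2\alpha)K-o(K)}$. Paths that avoid $U$ for the first or the last $\alpha K^3$ units of time contribute a kernel whose norm is,
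by (\ref{slabub}), at most
$$
\exp\bigl(-\rho\,[\,y+\alpha+\alpha(1-\alpha)^{-2}\,]K+o(K)\bigr).
$$
This is negligible in comparison. Cut every other path at its first entrance to $U$ and its last exit from $U$, each of which is at an arrow or at an end
of $[0,s]$. These paths contribute a kernel of norm at most $CK^6|U|P^*$, where $P^*$ is the supremum of $p^K_t(x,x')$ over $x,x'\in U$ and $t\ge yK^3$.
Hence $P^*\ge e^{-\rho yK-C\alpha K-o(K)}$. Going directly from the root to $x$, and from $x'$ back to the root, costs at most another factor
$e^{-C\alpha K}$. Since $\alpha$ is arbitrary, the result follows.
\end{proof}

The next argument, an embedded branching process, is taken from Lalley and Sellke (1998).

\begin{lemma}\label{spread}
For $0<\delta<1$ there are $n$ and $c>0$ with the following property. If $j$ is a large multiple of $n$ and we start from the root of $\T_j$, then with
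probability at least $c$, at least $b^{(1-\delta)j/2}$ leaves are reached by paths that visit no leaf earlier.
\end{lemma}

\begin{proof}
Choose $m$ with $u(m)>b^{-(1+\delta/4)m/2}$, and then $R$ so that this inequality still holds when paths must stay within distance $R$ of their starting
point. In $\T_n$, concatenate such paths in the direction of a given leaf, and go directly through a bounded number of levels at the top and bottom. For
large $n$, the leaf is reached, with no earlier visit to a leaf, with probability at least $b^{-(1+\delta/2)n/2}$. Restart from each leaf so reached, at the
time it is first reached, in the copy of $\T_n$ below it. This gives a Galton--Watson process with bounded offspring and mean at least
$b^{(1-\delta/2)n/2}$, and the result follows from its second moment.
\end{proof}

\section{Proofs of Theorems \ref{llt}--\ref{canopy}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{llt}]
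By Proposition \ref{lln}$(b)$,
$$
p_t=\frac3{at}\int_{t/3}^{2t/3}p_rp_{t-r}\,dr+o(t^{-3/2})\,\Xi.
$$
Apply this again to both factors and use (\ref{norm}). Up to an error $o(t^{-3/2})\Xi$, the kernel $p_t$ is then an average of kernels
$a^{-3}p_{t_1}p_{t_2}p_{t_3}p_{t_4}$ with $\sum t_i=t$ and $t_i\ge t/9$. We evaluate these with (\ref{inversion}).

On $[0,\pi/2]$, substitute $\theta/\sqrt t$ for $\theta$. By (\ref{point}) the integrand is dominated by a multiple of
$\theta^2\min\{1,\theta^{-4}\}$. By (\ref{clt}), uniformly in the $t_i$, this part is asymptotic to
$$
a\,\Xi(n)\,\frac{2b(b+1)}{\pi(b-1)^2}\,t^{-3/2}\int_0^\infty\theta^2e^{-v\theta^2/2}\,d\theta.
$$
The integral equals $\sqrt{\pi/2}\,v^{-3/2}$, so this is the expression in the theorem.

By the same domination, the part over $[\pi/2,\pi]$ is $o(t^{-3/2})$ provided that
$$
m=\limsup_{t\to\infty}\sup_{\pi/2\le\theta\le\pi}|\hat p_t(\theta)|=0.
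$$
Considering the last unit of time, we have $p_t\ge c\,p_{t-1}(I+A)$. The kernel $I+A$ has norm $1+2\sqrt b$, while its transform $1+2\sqrt b\cos\theta$ has
absolute value at most $2\sqrt b-1$ on $[\pi/2,\pi]$. Hence $|\hat p_t(\theta)|\le a_t-2c\,a_{t-1}$ there, so $m<a$. But (\ref{cut}) gives $m\le m^2/a$, so
$m=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{below}]
Speeding up time by $1+\ep=\lambda_2/\lambda$ gives the process with infection rate $\lambda_2$ and recovery rate $1+\ep$. Call its kernel $p^\ep_t$. By
Proposition \ref{kill}, $\|p^\ep_{s/\ep}\|\to ae^{-\kappa s}$ for each $s>0$. Taking $s$ large and using submultiplicativity, we have for small $\ep$
\begin{equation}\label{epsub}
p_t^\ep(0)\le\|p^\ep_t\|\le C_\delta\,e^{-(1-\delta)\kappa\ep t}.
\end{equation}
Thus $\liminf\eta/\ep\ge\kappa$. In the other direction, any two sites of $\T_K$ are joined in unit time with positive probability, so
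$p^\ep_{t+2}(0)\ge c_K\|p^K_t\|$ and $(1+\ep)\eta\le\eta_K$. Choosing $K$ with $\ep K^2\to\omega$, Proposition \ref{rate} gives
$\limsup\eta/\ep\le\kappa+\rho/\omega$, and $\omega$ is arbitrary.

We turn to $\mu=\mu(\lambda,0)=-\log(\sqrt b\,\beta)$. By Propositions \ref{bm} and \ref{kill}, with (\ref{epsub}) for domination, for each $y\ge0$,
\begin{align*}
\ep\int_0^\infty\sum_{x:H(x)\ge y/\sqrt\ep}p^\ep_t(x)w(x)\,dt
&\to a\int_0^\infty e^{-\kappa s}\,\P(\sqrt{vs}\,\mathcal N\ge y)\,ds\\
&=\frac a{2\kappa}\,e^{-y\sqrt{2\kappa/v}},
\end{align*}
where $\mathcal N$ is standard normal. By Proposition \ref{gf} and (\ref{sphere}), the left side is comparable to $\ep\mu^{-2}e^{-\mu y/\sqrt\ep}$, with
constants that do not depend on $y$ or $\ep$. Taking $y=0$ shows that $\mu\asymp\sqrt\ep$. Taking $y$ large then shows that
$\mu/\sqrt\ep\to\sqrt{2\kappa/v}$. The formula of Lalley and Sellke gives $1/2-\mu/\log b$ for the ratio of the dimensions.
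\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Fix a large integer $M$ and a small $\delta>0$.

\mn\emph{Upper bound.} For $1\le i\le M$ let
$$
K_i=\lfloor ih/M\rfloor,\qquad s_i=(1+3\delta)\,\frac{h\log b}{2M}\,\frac{K_i^2}\rho.
$$
By (\ref{slabub}), $\|p^{K_i}_{s_i}\|\le Cb^{-(1+\delta)h/(2M)}$. Let $U_0=\T_h$, and for $i\ge1$ let $U_i$ be the set of vertices of height more than $K_i$.
Then $|U_i|\le Cb^{(M-i)h/M}$ and $U_M=\emptyset$. Divide time into consecutive intervals $J_1,\ldots,J_M,J'_M,\ldots,J'_1$, where $J_i$ and $J'_i$ have length
$s_i$.

Suppose a path lasts through all of these intervals. Let $i$ be the largest index for which it visits $U_i$ during $J_i$, with $i=0$ if there is none, and define
$i'$ in the same way from the $J'_i$. Both are less than $M$. Keep the part of the path from its last visit to $U_i$ in $J_i$ until its first visit to $U_{i'}$ in
$J'_{i'}$, using the initial or final time if the index is 0. Each end of this part is at an arrow or at the end of an interval. During the intervening intervals
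$J_k$ and $J'_k$ the path stays in a copy of $\T_{K_k}$. Summing over the two ends and using operator norms in between, the probability of such a path is at most
$$
Ch^6\,|U_i|^{1/2}|U_{i'}|^{1/2}\,b^{-(1+\delta)(2M-i-i')h/(2M)}\le Ch^6\,b^{-\delta h/M}.
$$
So $\tau_h\le2\sum_is_i$ with probability tending to 1, and
$$
\frac2{h^3}\sum_{i=1}^Ms_i\le(1+3\delta)\,\frac{\log b}\rho\cdot\frac1{M^3}\sum_{i=1}^Mi^2.
$$

\mn\emph{Lower bound.} Take $n$ from Lemma \ref{spread}, let $j$ be the largest multiple of $n$ that is at most $h/(M+1)$, and now put
$$
s_i=(1-3\delta)\,\frac{j\log b}2\,\frac{(ij)^2}\rho,\qquad S=\sum_{i=1}^{M-1}s_i.
$$
Start from the root of $\T_{(i+1)j}$. By Lemma \ref{spread}, with probability at least $c$ the infection reaches the roots of $b^{(1-\delta)j/2}$ disjoint copies of
$\T_{ij}$, without using the marks and arrows inside them. By Lemma \ref{root}, each of these roots is infected again after a delay of at least $s_i$, using only its
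own copy, with probability at least $b^{-(1-2\delta)j/2}$. These events are independent, so with probability at least $c/2$ one of them occurs. Restart at the first
time this happens, and repeat for $i=M-1,\ldots,1$. We conclude that the process started from the root of $\T_{Mj}$ survives until time $S$ with probability at least
$c'=(c/2)^M$.

By time reversal, with probability at least $c'$ there is a path in $\T_{Mj}$ from time 0 to the root at time $S$. So with probability at least $(c')^2$ there is a path
from time 0 to time $2S$. Since $\T_h$ contains at least $b^j$ disjoint copies of $\T_{Mj}$, we have $\tau_h\ge2S$ with probability tending to 1, and
$$
\frac{2S}{h^3}\to(1-3\delta)\,\frac{\log b}\rho\cdot\frac1{(M+1)^3}\sum_{i=1}^{M-1}i^2.
$$
As $M\to\infty$ and $\delta\to0$, both bounds tend to $(\log b)/(3\rho)=2\log b/(3\pi^2v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canopy}]
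Let $G^K$ and $G^{K,\lambda}$ be the Green functions on $\T_K$ with infection rates $\lambda_2$ and $\lambda=\lambda_2+\delta$. By (\ref{slabub}), $\|G^K\|\le CK^2$.
Cutting a path at the extra arrows it uses gives
$$
G^{K,\lambda}\le\sum_{k\ge0}G^K(\delta AG^K)^k.
$$
So if $K=\lfloor c/\sqrt\delta\rfloor$ with $c$ small, then $\|G^{K,\lambda}\|\le CK^2$. The row of $G^{K,\lambda}$ at the root takes the same value at all $b^K$ leaves, so
this value is at most $CK^2b^{-K/2}$. It bounds the probability that a given leaf ever infects the root of $\T_K$. To survive on the canopy tree, the infection started
from a leaf must do just that, and the result follows.
\end{proof}

\section*{References}

\mn Aizenman, M. and Newman, C. M. (1984). Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} {\bf 36}, 107--143.

\mn Berestycki, J., Berestycki, N., and Schweinsberg, J. (2014). Critical branching Brownian motion with absorption: survival probability. \emph{Probab. Theory Related Fields} {\bf 160}, 489--520.

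\mn Bezuidenhout, C. and Grimmett, G. (1991). Exponential decay for subcritical contact and percolation processes. \emph{Ann. Probab.} {\bf 19}, 984--1009.

\mn Cranston, M., Mountford, T., Mourrat, J.-C., and Valesin, D. (2014). The contact process on finite homogeneous trees revisited. \emph{ALEA} {\bf 11}, 385--408.

\mn Durrett, R. and Jung, P. (2007). Two phase transitions for the contact process on small worlds. \emph{Stoch. Proc. Appl.} {\bf 117}, 1910--1927.

\mn Fernley, J. (2026). The second phase transition of the contact process on a random regular graph. \emph{Electron. J. Probab.} {\bf 31}, paper 103.

\mn Fig\`a-Talamanca, A. and Nebbia, C. (1991). \emph{Harmonic Analysis and Representation Theory for Groups Acting on Homogeneous Trees.} Cambridge University Press.

\mn Gou\"ezel, S. and Lalley, S. P. (2013). Random walks on co-compact Fuchsian groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 46}, 129--173.

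\mn Hueter, I. and Lalley, S. P. (2000). Anisotropic branching random walks on homogeneous trees. \emph{Probab. Theory Related Fields} {\bf 116}, 57--88.

\mn Hutchcroft, T. and Pan, M. (2024). Dimension jump at the uniqueness phase transition for percolation in $T\times\mathbb Z^d$. Preprint.

\mn Kesten, H. (1978). Branching Brownian motion with absorption. \emph{Stoch. Proc. Appl.} {\bf 7}, 9--47.

\mn Lalley, S. P. (1999). Growth profile and invariant measures for the weakly supercritical contact process on a homogeneous tree. \emph{Ann. Probab.} {\bf 27}, 206--225. Correction in {\bf 30} (2002), 2108--2112.

\mn Lalley, S. P. (2006). The weak/strong survival transition on trees and nonamenable graphs. \emph{Proceedings of the International Congress of Mathematicians, Madrid}, Vol. III, 637--647.

\mn Lalley, S. P. and Sellke, T. (1998). Limit set of a weakly supercritical contact process on a homogeneous tree. \emph{Ann. Probab.} {\bf 26}, 644--657.

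\mn Liggett, T. M. (1996). Multiple transition points for the contact process on the binary tree. \emph{Ann. Probab.} {\bf 24}, 1675--1710.

\mn Liggett, T. M. (1999). \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes.} Springer, Berlin.

\mn Morrow, G. J., Schinazi, R. B., and Zhang, Y. (1994). The critical contact process on a homogeneous tree. \emph{J. Appl. Probab.} {\bf 31}, 250--255.

\mn Mourrat, J.-C. and Valesin, D. (2016). Phase transition of the contact process on random regular graphs. \emph{Electron. J. Probab.} {\bf 21}, 1--17.

\mn Pemantle, R. (1992). The contact process on trees. \emph{Ann. Probab.} {\bf 20}, 2089--2116.

\mn Sawyer, S. (1978). Isotropic random walks in a tree. \emph{Z. Wahrsch. Verw. Gebiete} {\bf 42}, 279--292.

\mn Schonmann, R. H. (1998). The triangle condition for contact processes on homogeneous trees. \emph{J. Stat. Phys.} {\bf 90}, 1429--1440.

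\mn Stacey, A. M. (1996). The existence of an intermediate phase for the contact process on trees. \emph{Ann. Probab.} {\bf 24}, 1711--1726.

\mn Stacey, A. M. (2001). The contact process on finite homogeneous trees. \emph{Probab. Theory Related Fields} {\bf 121}, 551--576.

\mn Watts, D. J. and Strogatz, S. H. (1998). Collective dynamics of `small-world' networks. \emph{Nature} {\bf 393}, 440--442.

\mn Wu, C. C. (1995). The contact process on a tree: behavior near the first phase transition. \emph{Stoch. Proc. Appl.} {\bf 57}, 99--112.

\end{document}
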